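\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}^2}
\newcommand{\md}{\mathrm{d}}
\newcommand{\g}{\gamma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Tr}{\partial_t+v\cdot\nabla_x}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\allowdisplaybreaks

\begin{document}

\title[Scale-critical regularity]{Scale-Critical Regularity Criteria for the Space Inhomogeneous Polyatomic and Monatomic Boltzmann Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider large solutions of the Boltzmann equation in $\R^3$ with cut-off hard potentials of exponent $\g\in(0,1]$, for a polyatomic gas with continuous internal energy and for a monatomic gas. The equation has two independent scalings, and exactly one mixed Lebesgue norm of the mass density, that of $L^{1/(1-\g)}_tL^{3/\g}_x$, is invariant under both. We prove three results. First, blow-up forces a universal amount of the weak form of this norm into arbitrarily small balls. This gives a Ladyzhenskaya--Prodi--Serrin criterion for $\g<1$, and concentration of the $L^3$ norm of the density for hard spheres. Second, a solution whose critical norm is eventually small is global and scatters. Third, for polyatomic hard spheres the mass itself must concentrate at the critical rate, up to a logarithm. Nothing is assumed on the local energy, the local entropy or the vacuum.
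\end{abstract}

\maketitle

\section{Introduction}

The Boltzmann equation with a continuous internal energy \cite{BL,BDLP} is a standard kinetic description of gases whose molecules rotate and vibrate. Its space homogeneous theory now includes well-posedness, moments and $L^p$ bounds \cite{GP,ACG,ACLp}. Most recently, Alonso and \v Coli\'c \cite{AC} proved that the polyatomic gain operator is smoothing and deduced the propagation of first derivatives. They name the space inhomogeneous equation as a field of application for estimates of this kind.

For the inhomogeneous equation with large data, regularity cannot be taken for granted, even in the monatomic case. One then asks which quantity must become large if a singularity forms. For the incompressible Navier--Stokes equations the classical answers are given by scale-invariant norms \cite{Leray,Serrin,KK,ESS}. This paper gives an answer of the same kind for the Boltzmann equation, in terms of the mass density alone. A single proof covers polyatomic gases and the classical monatomic gas, including hard spheres.

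\subsection{The equation and its scalings}
We study
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q^+(f,f)-\nu[f]\,f,\qquad f(0)=f_0,\qquad x\in\R^3,\quad z\in Z,
\end{equation}
where $z$ is the state of a molecule, in two cases.
\begin{itemize}
\item \emph{Polyatomic gas.} Here $z=(v,I)\in\R^3\times\R_+$, $\md z=I^\alpha\,\md I\,\md v$ with $\alpha\ge0$, and $d=5+2\alpha$. The usual distribution function is $I^\alpha f$.
\item \emph{Monatomic gas.} Here $z=v\in\R^3$, $\md z=\md v$ and $d=3$. We set $I=0$ in all formulas.
\end{itemize}
The operators are defined in Section \ref{Sec:model}. The kernel is of hard potential type, with exponent $0<\g\le1$ and bounded angular part $b$. We refer to $\g=1$ as hard spheres. The mass density is
\[
\rho(t,x)=\int_Zf(t,x,z)\,\md z .
\]
If $f$ is a solution, so is
\begin{equation}\label{scaling}
\lambda_1\lambda_2^{d+\g}\,f(\lambda_1t,\ \lambda_1\lambda_2x,\ \lambda_2v,\ \lambda_2^2I),\qquad \lambda_1,\lambda_2>0 .
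\end{equation}
This multiplies $\|\rho\|_{L^q_tL^p_x}$ by $\lambda_1^{1-1/q-3/p}\lambda_2^{\g-3/p}$. The only invariant choice is therefore
\[
p=\frac3\g,\qquad q=\frac1{1-\g}.
\]

\subsection{Functional spaces}
Let $w(z)=(1+\frac12|v|^2+I)^{1/2}$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. A function is \emph{rapidly decaying} if $\langle x\rangle^kw^kf\in L^\infty$ for every $k$. A \emph{regular solution} on $[0,T)$ is a nonnegative solution of \eqref{BE} along characteristics for which each of these norms is bounded on compact time intervals. Regular solutions conserve the mass $M=\iint f$ and the quantity $\mathcal E=\iint w^2f$. The following local result is proved in the Appendix.

\begin{proposition}[Local theory]\label{Prop:local}
Every rapidly decaying $f_0\ge0$ gives rise to a unique maximal regular solution, defined on an interval $[0,T_*)$. If $T_*<\infty$, then $\int_Zwf\,\md z$ is unbounded on $[0,T_*)\times\R^3$. If $\nabla_{x,v}f_0$ is rapidly decaying, then $w^k\nabla_{x,v}f$ is bounded on compact subintervals of $[0,T_*)$ for every $k$.
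\end{proposition}

We write $\|\varrho\|_{L^{p,\infty}(B)}=\sup_{\lambda>0}\lambda\,|\{x\in B:|\varrho|>\lambda\}|^{1/p}$ for the weak $L^p$ norm. For a time interval $J$ and $0<\ell\le\infty$, the \emph{critical size} of the density is
\begin{equation}\label{defN}
\cN_\ell(J)=\sup_{J'\subset J}\ \frac1{|J'|^\g}\int_{J'}\ \sup_{x\in\R^3}\|\rho(t)\|_{L^{3/\g,\infty}(B_\ell(x))}\,\md t ,
\end{equation}
where $J'$ runs over bounded intervals and $B_\infty(x)=\R^3$. This quantity is invariant under \eqref{scaling} when $J$ and $\ell$ are rescaled accordingly. By H\"older's inequality,
\begin{equation}\label{holder}
\cN_\ell(J)\le\cN_\infty(J)\le\|\rho\|_{L^{1/(1-\g)}(J;L^{3/\g})}.
\end{equation}

Throughout, $C$ depends only on $\g$, $\alpha$ and $b$, and $C_k$ may also depend on $k$. Pointwise statements hold almost everywhere. The exponent conjugate to $p$ is $p'$.

\subsection{Overview of previous results}

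\subsubsection{Large data and singularities}
Global renormalized solutions exist for monatomic gases \cite{DL} and for mixtures with polyatomic species \cite{LN}. For hard spheres they need not be unique \cite{OAI}. Global bounded solutions for a polyatomic gas have been constructed near equilibrium and for small relative entropy \cite{DuanLi,KoSon}. Finite-time singularities have been constructed for very hard potentials, outside the range considered here, for the Landau equation \cite{BCG} and for the cut-off Boltzmann equation \cite{JSW}. Obstructions to such constructions in the physical range are discussed in \cite{GHS}.

\subsubsection{Conditional regularity}
Without cut-off, solutions stay smooth under pointwise bounds on the mass, energy and entropy densities \cite{IMS,IS}. These hypotheses are relaxed in \cite{HST,FRW}. With cut-off, the closest result is due to He, Jiang, Kim, Lee and Park \cite{HJK}. On the torus, they obtain weighted $L^\infty$ bounds, uniqueness and relaxation from a bound on $\int W(v)\sup_xf\,\md v$, where the weight $W$ grows at least quadratically. For the BGK model, Lee \cite{Lee} obtains uniform bounds and relaxation from an upper bound on the density.

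All these criteria ask for bounds that are pointwise in $x$, and those for the Boltzmann equation involve more than the mass. We know of no earlier criterion for the Boltzmann equation in terms of a scale-invariant norm of the density.

\section{Presentation of the main results}\label{Sec:main}

From now on, $f$ is the maximal regular solution of Proposition \ref{Prop:local}, under the assumptions \eqref{assumption} below. The gas is polyatomic or monatomic unless stated otherwise. The size of $f_0$ is arbitrary.

\begin{theorem}[Main result I: Critical regularity criterion]\label{Th1}
There is $\varepsilon_0>0$, depending only on $\g$, $\alpha$ and $b$, such that if $T_*<\infty$, then
\begin{equation}\label{main}
\cN_\ell\big([t_0,T_*)\big)>\varepsilon_0\qquad\text{for all }t_0<T_*\text{ and all }\ell>0 .
\end{equation}
In particular, $T_*<\infty$ has the following consequences.

\noindent 1. (Hard potentials.) If $0<\g<1$, then
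\[
\int_0^{T_*}\|\rho(t)\|_{L^{3/\g}}^{1/(1-\g)}\,\md t=\infty
\qquad\text{and}\qquad
\limsup_{t\to T_*}\,(T_*-t)^{1-\g}\|\rho(t)\|_{L^{3/\g,\infty}}\ge\g\,\varepsilon_0 .
\]
\noindent 2. (Hard spheres.) If $\g=1$, there are $t_n\to T_*$, $x_n\in\R^3$ and $\ell_n\to0$ such that
\[
\|\rho(t_n)\|_{L^{3,\infty}(B_{\ell_n}(x_n))}\ge\varepsilon_0 .
\]
Hence $\{\rho(t)^3\}_{t<T_*}$ is not uniformly integrable, and $\sup_{t<T_*}\|\rho(t)\|_{L^p}=\infty$ for every $p>3$.
\end{theorem}

The proof is given in Section \ref{Sec:proof1}. Part 1 corresponds to the criterion of Ladyzhenskaya, Prodi and Serrin and to Leray's blow-up rate. Part 2 corresponds to the small weak-$L^3$ criterion \cite{KK}.

Smallness of $\cN_\ell$ does not make collisions a perturbation of free transport. For $\g=1$, consider two opposite beams of length $1$, thickness $\eta\ll1$ and density $\eta^{-1/2}$. Their $L^3$ norm tends to zero with $\eta$, while their optical depth $\eta^{-1/2}$ tends to infinity. The loss term is therefore essential in the proof.

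As for dispersive equations, the critical norm also governs the behavior for large times.

\begin{theorem}[Main result II: Global existence and scattering]\label{Th2}
Assume that $\cN_\infty([t_0,T_*))\le\varepsilon_0$ for some $t_0<T_*$. This holds in particular if $\g<1$ and $\rho\in L^{1/(1-\g)}(0,T_*;L^{3/\g})$. Then $T_*=\infty$, and there is $f_\infty\ge0$ such that, as $t\to\infty$,
\[
f(t,x+tv,z)\to f_\infty(x,z)\quad\text{in }L^p(\R^3\times Z)\text{ for every }1<p\le8 .
\]
\end{theorem}

A polyatomic collision spreads its products over a full-dimensional set of states, whereas a monatomic one leaves them on a sphere. This allows the $L^3$ norm to be replaced by the mass.

\begin{theorem}[Main result III: Concentration of mass]\label{Th3}
Let the gas be polyatomic, let $\g=1$, and set
\[
\mathsf m(\ell)=\sup_{t<T_*,\ x\in\R^3}\ \int_{B_\ell(x)}\rho(t,y)\,\md y .
\]
If $T_*<\infty$, then $\int_0^1\mathsf m(\ell)\,\ell^{-3}\,\md\ell=\infty$. In particular, for every $\eta>0$ there are $t_n\to T_*$ and balls of radii $\ell_n\to0$ which contain a mass at least $\ell_n^2|\log\ell_n|^{-1-\eta}$ at time $t_n$.
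\end{theorem}

The mass of a ball divided by $\ell^2$ is its inverse Knudsen number. So, up to a logarithm, a singularity needs arbitrarily small regions that are opaque to their own molecules. Theorems \ref{Th2} and \ref{Th3} are proved in Section \ref{Sec:proof23}.

The argument has two parts. In Section \ref{Sec:gain} we show that $F=(w^kf)^8$ is a subsolution of a \emph{linear} branching process. A collision at relative speed $L$ removes a particle and emits a bounded number of new ones, spread over velocities at scale $L$. In Section \ref{Sec:generation} we follow a particle emitted at scale $L'$ to its next collision, at scale $L$. If $L\lesssim L'$, dispersion and the critical norm make this collision unlikely. If $L\gg L'$, it may be certain, but it happens only once. Counting collisions with the weight $L^{-\kappa}$, for a suitable $0<\kappa<\g$, turns both facts into a contraction from one generation to the next.

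Several ingredients are classical. The Radon transform structure of the gain term and its use in $L^p$ estimates go back to \cite{Carleman,Lions,W,MV}, and polyatomic counterparts are in \cite{ACLp,AC}. The small factor gained from high velocity weights is of Povzner type \cite{Povzner,Arkeryd,IMS}. The dispersion estimates are those of \cite{BD,CP}. Using a Lorentz norm to remove a logarithmic divergence in time is an idea of Meyer \cite{Meyer} and Yamazaki \cite{Yamazaki}.

\begin{remark}
We do not decide whether $T_*$ can be finite, nor whether a large bound in $L^\infty_tL^3_x$ suffices for hard spheres, as it does in \cite{ESS}. Periodic solutions, unbounded angular kernels and exponents $\g>1$ are not covered. For $\g>1$, no Lebesgue norm of $\rho$ is invariant under \eqref{scaling}.
\end{remark}

\section{The collision model}\label{Sec:model}

\subsection{Binary collisions}
The molecular mass is $1$. The \emph{relative speed} of two states is the square root of their energy in the center of mass frame,
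\[
\theta=\theta(z,z_*)=\Big(\tfrac14|v-v_*|^2+I+I_*\Big)^{1/2}.
\]
For $\sigma\in\bS$ and $r,R\in[0,1]$, the collision produces
\[
v',\,v_*'=\frac{v+v_*}2\pm\sqrt R\,\theta\sigma,\qquad I'=r(1-R)\theta^2,\qquad I_*'=(1-r)(1-R)\theta^2 .
\]
In the polyatomic case, $(r,R)$ is distributed according to the probability measure
\[
\Pi=c_\alpha\,r^\alpha(1-r)^\alpha(1-R)^{2\alpha+1}\sqrt R\,\md r\,\md R .
\]
In the monatomic case, $\Pi$ is a probability measure carried by $R=1$.

\subsection{Collision operator and assumptions on the kernel}
With $b=b\big(\sigma\cdot\frac{v-v_*}{|v-v_*|}\big)$, we set
\[
Q^+(f,g)(z)=\int f(z')g(z_*')\,\theta^\g\,b\,\md\sigma\,\md\Pi\,\md z_*,\qquad
\nu[g](z)=\int g(z_*)\,\theta^\g\,\md z_* .
\]
This is the operator of \cite{AC}, written for the density with respect to $\md z$. We assume
\begin{equation}\label{assumption}
0<\g\le1,\qquad\alpha\ge0,\qquad0\le b\in L^\infty,\qquad\int_{\bS}b\,\md\sigma=1 .
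\end{equation}
The last condition is a normalization. By microreversibility \cite{BDLP,GP},
\begin{equation}\label{weak}
\int Q^+(f,g)\,\phi\,\md z=\int f(z)g(z_*)\,\phi(z')\,\theta^\g\,b\,\md\sigma\,\md\Pi\,\md z_*\,\md z .
\end{equation}

\subsection{Kernel form of the gain operator}
We now denote the incoming states by $y,y_*$ and an outgoing state by $z$. We say that $z$ is \emph{reachable} from $(y,y_*)$ if some choice of $(\sigma,r,R)$ produces it. Any two states satisfy
\begin{equation}\label{geom1}
|w(y)-w(y_*)|\le2\theta(y,y_*),\qquad\theta(y,y_*)^2\le w(y)^2+w(y_*)^2 .
\end{equation}
If $z$ is reachable and $\theta=\theta(y,y_*)$, then
\begin{equation}\label{geom2}
\theta(z,y),\ \theta(z,y_*)\le2\theta,\qquad\theta\le\theta(z,y)+\theta(z,y_*),\qquad w(z)^2\le w(y)^2+w(y_*)^2-1 .
\end{equation}
Also, $\{y:\theta(y,y_*)\le L\}$ and $\{w\le L\}$ have measure at most $CL^d$.

For $f,g\ge0$ we have
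\begin{equation}\label{kernel}
Q^+(f,g)(z)\le C\int f(y)g(y_*)\,\theta^\g\,\md\Lambda_z(y,y_*),
\end{equation}
where $\Lambda_z$ is symmetric in $(y,y_*)$ and is carried by the pairs from which $z$ is reachable. On that set,
\[
\md\Lambda_z=\frac{\md y\,\md y_*}{\theta^d}\quad\text{(polyatomic)},\qquad\qquad
\md\Lambda_z=\frac{\md S(y)\,\md y_*}{\theta\,\theta(z,y_*)}\quad\text{(monatomic)}.
\]
The second formula is Carleman's representation \cite{Carleman}, and $\md S$ is the area measure on the plane through $z$ orthogonal to $z-y_*$. For the first, compute
\[
\md z'=\tfrac12\theta^d\,r^\alpha(1-R)^{\alpha+1}\sqrt R\,\md r\,\md R\,\md\sigma .
\]
In \eqref{weak}, the law of $z'$ thus has density $2c_\alpha b\,(1-r)^\alpha(1-R)^\alpha\theta^{-d}\le C\theta^{-d}$.

Below, $L$ and $L'$ always belong to $2^{\mathbb Z}$. For fixed $z$ and $y_*$, define
\[
\pi_L[\phi]=L^{-d}\int\phi(y)\,\md y\quad\text{(polyatomic)},\qquad\qquad
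\pi_L[\phi]=L^{-2}\int\phi(y)\,\md S(y)\quad\text{(monatomic)}.
\]
The integrals run over those $y$ for which $z$ is reachable from $(y,y_*)$ and $L\le\theta(y,y_*)<2L$. Then $\pi_L[1]\le C$, and $\pi_L=0$ unless $\theta(z,y_*)<4L$.

\section{A linear inequality for the gain operator}\label{Sec:gain}

The first lemma lets one incoming molecule carry the whole weight. The other acts as a background, at a rate comparable to its contribution to the loss term.

\begin{lemma}[Pointwise domination]\label{Lem:dom}
Let $k\ge4$. There is $C_k\ge1$ such that, with
\[
\chi(y,y_*)=\begin{cases}k^{-1/4}&\text{if }w(y)\ge k\,w(y_*),\\ C_k&\text{otherwise},\end{cases}
\]
\[
\cG[g;h](z)=\sum_L\int h(y_*)\,\theta(z,y_*)^\g\,\frac{\theta(z,y_*)}L\,\big(\pi_L[\chi^2g^2]\big)^{1/2}\,\md y_* ,
\]
all $f,h\ge0$ satisfy
\begin{equation}\label{dom}
w^kQ^+(f,h)\le C_0\big(\cG[w^kf;h]+\cG[w^kh;f]\big).
\end{equation}
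The constant $C_0$ does not depend on $k$.
\end{lemma}

\begin{proof}
\emph{Step 1: Choice of the carrier.} Put $\Omega=\theta(z,y_*)/\theta$ and $\Omega_*=\theta(z,y)/\theta$. By \eqref{geom2}, $\Omega,\Omega_*\le2$ and $\Omega+\Omega_*\ge1$. We claim that
\[
w(z)\le C\big(w(y)\,\Omega+w(y_*)\,\Omega_*\big).
\]
By symmetry assume $w(y)\ge w(y_*)$, so that $w(z)$ and $\theta$ are at most $2w(y)$. The claim is clear if $\Omega\ge\frac12$. Otherwise $\Omega_*\ge\frac12$, and it follows from $w(z)\le w(y_*)+2\theta\Omega$.

Since $\Lambda_z$ is symmetric, it suffices to bound the part of \eqref{kernel} where $w(y)\Omega\ge w(y_*)\Omega_*$ by $C\,\cG[g;h]$, with $g=w^kf$. On this part, $\lambda:=w(z)/w(y)\le C\Omega$. Hence
\[
w(z)^kf(y)\le C\,\Omega^3\lambda^{k-3}g(y).
\]
Where $L\le\theta<2L$, we have $\md\Lambda_z\le C\Omega^{-1}\md\pi_L(y)\,\md y_*$ and $\theta^\g\Omega^2\le2\,\theta(z,y_*)^{\g+1}/L$. It remains to show that, on this part,
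\begin{equation}\label{CS}
\pi_L[\lambda^{k-3}g]\le C\big(\pi_L[\chi^2g^2]\big)^{1/2}.
\end{equation}

\emph{Step 2: Proof of \eqref{CS}.} Where $w(y)<k\,w(y_*)$, use $\lambda\le C$ and the Cauchy--Schwarz inequality. This fixes $C_k$.

Where $w(y)\ge k\,w(y_*)$, the bounds \eqref{geom1} and \eqref{geom2} give
\begin{equation}\label{typeI}
w(y)\le3\theta\le6L,\qquad\lambda^2\le1+k^{-2}.
\end{equation}
The condition $\lambda^2\ge1-k^{-1/2}$ then confines $w(y)^2$ to an interval of length $Ck^{-1/2}L^2$. Such a shell has volume at most $Ck^{-1/2}L^d$, and in the monatomic case it meets every plane in an area at most $Ck^{-1/2}L^2$. So its $\pi_L$-measure is at most $Ck^{-1/2}$. On the shell $\lambda^{2k-6}\le C$, and off it $\lambda^{2k-6}\le Ck^{-1/2}$. Thus the integral of $\lambda^{2k-6}$ against $\pi_L$ over this region is at most $Ck^{-1/2}$, and the Cauchy--Schwarz inequality gives \eqref{CS}.
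\end{proof}

\begin{lemma}[Gain of integrability]\label{Lem:radon}
For fixed $y_*$ and $\phi\ge0$,
\[
\big\|\pi_L[\phi]^4\big\|_{L^3(\md z)}\le CL^{-2d/3}\int_{L\le\theta(y,y_*)<2L}\phi(y)^4\,\md y .
\]
In the polyatomic case, $\pi_L[\phi]^4$ is bounded pointwise by $CL^{-d}$ times the same integral.
\end{lemma}

\begin{proof}
In the polyatomic case, the pointwise bound is H\"older's inequality, and $z$ ranges over a set of measure at most $CL^d$.

In the monatomic case we may take $L=1$, $y_*=0$, and $\phi$ supported where $1\le\theta<2$. Write $z=\tau\omega$ with $\omega\in\bS$ and $0<\tau\le C$, and let $\mathcal R\psi(\omega,\tau)=\int_{y\cdot\omega=\tau}\psi\,\md S$ be the Radon transform. H\"older's inequality on the plane gives $\pi_1[\phi]\le C(\mathcal R(\phi^3))^{1/3}$. We conclude by the estimate of Oberlin and Stein \cite{OS},
\[
\|\mathcal R\psi\|_{L^4(\bS\times\R)}\le C\|\psi\|_{L^{4/3}(\R^3)},
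\]
applied to $\psi=\phi^3$.
\end{proof}

We call a function $S(x,z)\ge0$ an \emph{emission of scale $L$ and intensity $a(x)$} if, for some $c\in\R^3$,
\begin{equation}\label{emission}
S=0\ \text{ unless }\ |v-c|\le8L\ \text{ and }\ I\le64L^2,\qquad\|S(x,\cdot)\|_{L^3(\md z)}\le L^{-2d/3}a(x).
\end{equation}
Let $\cD_L$ be the grid of cubes of side $L$ in velocity space.

\begin{proposition}[Linear inequality]\label{Prop:linear}
Let $k\ge4$, $F=(w^kf)^8$ and $\nu=\nu[f]$. For $V\in\cD_L$, set
\begin{equation}\label{aV}
a_V(t,x)=\int_{\{y:\ v(y)\in V\}}F(y)\int_{L\le\theta<2L}\chi(y,y_*)^8f(y_*)\,\theta^\g\,\md y_*\,\md y .
\end{equation}
There are emissions $S_V(t)$ of scale $L$ and intensity $a_V(t)$, and a constant $C_1$ independent of $k$, such that
\begin{equation}\label{linear}
(\Tr+\nu)F\le C_1\sum_L\sum_{V\in\cD_L}S_V .
\end{equation}
In the polyatomic case, moreover, $S_V\le CL^{-d}a_V$.
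\end{proposition}

\begin{proof}
Let $g=w^kf$ and $A_L=(\pi_L[\chi^2g^2])^{1/2}$. By Lemma \ref{Lem:dom},
\[
(\Tr)F+8\nu F\le16\,C_0\,g^7\,\cG[g;f].
\]
Young's inequality gives $16\,C_0\,g^7A_L\le\frac12F+CA_L^8$. Only the scales $L>\theta(z,y_*)/4$ contribute, and the sum of $\theta(z,y_*)/L$ over them is at most $8$. So the right-hand side is bounded by
\[
4\nu F+C\sum_LL^\g\int f(y_*)\,\pi_L[\chi^2g^2]^4\,\md y_* .
\]
Split $g$ according to the cube $V\in\cD_L$ containing the velocity of $y$. For each $y_*$, boundedly many cubes occur. Thus \eqref{linear} holds with $S_V$ a constant multiple of
\[
L^\g\int f(y_*)\,\pi_L[\chi^2g^2\one_V]^4\,\md y_* .
\]
This function has the support required in \eqref{emission}, with $c$ the center of $V$. Its bounds follow from Minkowski's inequality and Lemma \ref{Lem:radon}.
\end{proof}

\section{From one collision to the next}\label{Sec:generation}

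We fix the exponents $s>1$, $\kappa$ and $\beta$ by
\begin{equation}\label{exponents}
s'=\frac{d+13}\g,\qquad\kappa=\frac{d+8}{s'}\in(0,\g),\qquad\beta=\frac7{20}.
\end{equation}
For $a\ge0$ on $\R^3$, let
\[
\|a\|_{s,1}=\int_0^\infty|\{a>\lambda\}|^{1/s}\,\md\lambda,\qquad\|a\|_\cA=\sum_K\|a\one_K\|_{s,1},
\]
where $K$ runs over the grid of unit cubes. The first is the Lorentz norm of $L^{s,1}$. Both are subadditive, and $\|a\|_{L^s}\le\|a\|_{s,1}$ and $\|a\|_{L^1}\le\|a\|_\cA$.

The setting of this section is as follows. Let $J=[t_0,t_1]\subset[0,T_*)$ and $t'\in J$. Let $S$ be an emission of scale $L'$ and intensity $a$, and let $G$ solve
\[
(\Tr+\nu)G=0\quad\text{on }[t',t_1],\qquad G(t')=S .
\]
The next collision is described by a scale $L$, a rate $\mu(t,x,z)$ and a density of partners $\varrho(t,x)$, subject to
\begin{equation}\label{mu}
0\le\mu\le\nu,\qquad\mu\le(2L)^\g\varrho,\qquad\varrho\le\rho,\qquad\sup_{t\in J}\|\varrho(t)\|_{L^1}\le M' .
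\end{equation}
For $V\in\cD_L$ we put
\[
h_V(t,x)=\int_{v\in V}\mu\,G\,\md z,\qquad h=\sum_Vh_V,\qquad\xi=\frac L{L'},\qquad\zeta(\xi)=\min(\xi,\xi^{-1})^{1/s'} .
\]
Time integrals run over $[t',t_1]$.

\begin{lemma}[A particle is removed only once]\label{Lem:once}
We have $\int\|h\|_{L^1}\md t\le C\|a\|_{L^1}$. If $\mu=0$ for $w>6L$, then $\int\|h\|_{L^1}\md t\le C\min(1,\xi^2)\|a\|_{L^1}$.
\end{lemma}

\begin{proof}
For $Z_0\subset Z$, integration of the equation for $G$ and H\"older's inequality give
\[
\iiint_{z\in Z_0}\nu\,G\le\iint_{z\in Z_0}S\le|Z_0|^{2/3}L'^{-2d/3}\|a\|_{L^1}.
\]
Take for $Z_0$ the set in \eqref{emission}, and then $\{w\le6L\}$. Note that $2d/3\ge2$.
\end{proof}

\begin{lemma}[Critical estimate]\label{Lem:critical}
Let $0<\varepsilon\le1$.

\noindent 1. If $|J|\le\delta\le1$ and $\cN_1(J)\le\varepsilon$, then
\begin{align}
\xi^{-\kappa}\sum_{V\in\cD_L}\int\|h_V\|_\cA\,\md t&\le C\zeta(\xi)\Big(\varepsilon^{10/s'}\|a\|_\cA+(1+M')\|a\|_{L^1}\Big),\label{crit1}\\
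\int\|h\|_{L^1}\,\md t&\le C\Big(M'^{\,\beta}\min(\xi,L\delta)^\g\Big)^{3/(2s')}\|a\|_\cA .\label{crit2}
\end{align}
\noindent 2. If $\cN_\infty(J)\le\varepsilon$, with no restriction on $|J|$, then
\begin{equation}\label{crit3}
\xi^{-\kappa}\sum_{V\in\cD_L}\int\|h_V\|_{s,1}\,\md t\le C\zeta(\xi)\,\varepsilon^{10/s'}\|a\|_{s,1}.
\end{equation}
\end{lemma}

\begin{proof}
We prove Part 1, and indicate the changes for Part 2 at the end. Let $N(t)=\sup_x\|\rho(t)\|_{L^{3/\g,\infty}(B_1(x))}$, so that $\int_{J'}N\,\md t\le\varepsilon|J'|^\g$ for every interval $J'\subset J$. Set
\[
m=10\quad\text{if }\xi\ge1,\qquad\qquad m=\frac{d+12}\g\quad\text{if }\xi<1 .
\]
Then $10\le m<s'$, and \eqref{exponents} gives
\begin{equation}\label{arith}
(1+\xi^{-1})^{3/s'}\,\xi^{\g m/s'-\kappa}\le C\zeta(\xi).
\end{equation}

\emph{Step 1: Reduction and dispersion.} Write $S=\sum_K\int_0^\infty\frac Sa\one_{K\cap\{a>\lambda\}}\,\md\lambda$. The map $S\mapsto h_V$ is linear, so we may assume $a=\one_\Sigma$, with $\Sigma$ contained in a unit cube.

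Let $\bar S(x,v)$ be the integral of $S$ against $I^\alpha\md I$, with $\bar S=S$ in the monatomic case. By \eqref{emission}, $\|\bar S(x,\cdot)\|_{L^P(\md v)}\le CL'^{-3/P'}\one_\Sigma(x)$ for $1\le P\le3$. With $\tau=t-t'$, we have
\[
h\le(2L)^\g\varrho\,u,\qquad u(t,x):=\int\bar S(x-\tau v,v)\,\md v=\tau^{-3}\int\bar S\Big(x_1,\frac{x-x_1}\tau\Big)\md x_1 .
\]
H\"older's inequality in the first formula for $u$, and Minkowski's inequality in the second, give
\begin{equation}\label{disp}
\|u(t)\|_{L^P}\le C\min\Big\{|\Sigma|^{1/P},\ (L'\tau)^{-3/P'}|\Sigma|\Big\},\qquad1\le P\le3 .
\end{equation}
The support of $u(t)$ meets at most $C(1+L'\tau)^3$ unit cubes.

\emph{Step 2: Short flights, $L'\tau\le1$.} Define $P\in(1,3)$ by $1/m'=\g/3+1/P$, so that $3/P'=\g+3/m$. Let $\tau_\Sigma=|\Sigma|^{1/3}/L'$. Boundedly many cubes are involved, so H\"older's inequality for weak norms and \eqref{disp} give
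\[
\sum_K\|h(t)\|_{L^{m',\infty}(K)}\le CL^\g N(t)\,|\Sigma|^{1/P}\min\big\{1,(\tau_\Sigma/\tau)^{\g+3/m}\big\}.
\]
Integrate over $\tau\le\tau_\Sigma$ and over the intervals $2^j\tau_\Sigma\le\tau\le2^{j+1}\tau_\Sigma$, $j\ge0$. The resulting series $\sum_j2^{-3j/m}$ converges, and therefore
\begin{equation}\label{short}
\int_{L'\tau\le1}\sum_K\|h\|_{L^{m',\infty}(K)}\,\md t\le C\varepsilon L^\g\tau_\Sigma^\g|\Sigma|^{1/P}=C\varepsilon\,\xi^\g|\Sigma|^{1/m'} .
\end{equation}

\emph{Step 3: Long flights.} Here we use the mass of the partners. On a unit cube,
\[
\|\varrho\|_{L^{30/17}(K)}\le C\|\varrho\|_{L^1(K)}^\beta\|\varrho\|_{L^{3,\infty}(K)}^{1-\beta}\le C\|\varrho\|_{L^1(K)}^\beta N(t)^{1-\beta}.
\]
Since $\frac{17}{30}+\frac13=\frac9{10}$, H\"older's inequality on each cube, and then over the cubes meeting the support of $u(t)$, gives
\begin{equation}\label{long0}
\sum_K\|h(t)\|_{L^{10/9}(K)}\le CL^\g M'^{\,\beta}N(t)^{1-\beta}(1+L'\tau)^{2-3\beta}\|u(t)\|_{L^3}.
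\end{equation}
For intervals $J'\subset J$ we have $\int_{J'}N^{1-\beta}\md t\le|J'|^\beta(\varepsilon|J'|^\g)^{1-\beta}\le|J'|^\g$, because $|J'|\le1$.

For $L'\tau\ge1$, use $\|u\|_{L^3}\le C(L'\tau)^{-2}|\Sigma|$ and sum over the intervals where $2^j\le L'\tau\le2^{j+1}$. The series $\sum_j2^{j(\g-3\beta)}$ converges, as $3\beta>1\ge\g$. Since $m'\le10/9$, we obtain
\begin{equation}\label{long}
\int_{L'\tau\ge1}\sum_K\|h\|_{L^{m',\infty}(K)}\,\md t\le CM'^{\,\beta}\xi^\g|\Sigma| .
\end{equation}

For all $\tau$, \eqref{disp} and $|\Sigma|\le1$ give $\|u\|_{L^3}\le C(1+L'\tau)^{-2}|\Sigma|^{1/3}$. Inserting this in \eqref{long0},
\[
\int\|h\|_{L^1}\md t\le CM'^{\,\beta}|\Sigma|^{1/3}L^\g\sum_{j\ge0}2^{-3\beta j}\min\Big(\frac{2^j}{L'},\delta\Big)^\g\le CM'^{\,\beta}\min(\xi,L\delta)^\g|\Sigma|^{1/3}.
\]
By Lemma \ref{Lem:once}, the left-hand side is also at most $C|\Sigma|$. The geometric mean of these two bounds, with exponents $\frac3{2s'}$ and $1-\frac3{2s'}$, is \eqref{crit2}.

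\emph{Step 4: Interpolation.} At most $C(1+\xi^{-1})^3$ of the functions $h_V$ are nonzero. For each $t$ and $K$,
\[
\sum_V|K\cap\{h_V>\lambda\}|\le\frac1\lambda\int_{K\cap\{h>\lambda\}}h\,\md x\le C\min\Big\{\frac{\|h\|_{L^1(K)}}\lambda,\ \frac{\|h\|_{L^{m',\infty}(K)}^{m'}}{\lambda^{m'}}\Big\}.
\]
Apply H\"older's inequality in $V$ and integrate in $\lambda$. As $1<s<m'$, this gives
\[
\sum_V\|h_V\one_K\|_{s,1}\le C(1+\xi^{-1})^{3/s'}\,\|h\|_{L^1(K)}^{1-m/s'}\,\|h\|_{L^{m',\infty}(K)}^{m/s'} .
\]
Now apply H\"older's inequality in $(t,K)$. Lemma \ref{Lem:once}, \eqref{short} and \eqref{long} yield
\begin{align*}
\sum_V\int\|h_V\|_\cA\,\md t&\le C(1+\xi^{-1})^{3/s'}\,|\Sigma|^{1-m/s'}\,\xi^{\g m/s'}\big(\varepsilon|\Sigma|^{1/m'}+M'^{\,\beta}|\Sigma|\big)^{m/s'}\\
&\le C(1+\xi^{-1})^{3/s'}\,\xi^{\g m/s'}\big(\varepsilon^{10/s'}|\Sigma|^{1/s}+(1+M')|\Sigma|\big).
\end{align*}
With \eqref{arith}, this is \eqref{crit1}.

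For Part 2, replace the grid of unit cubes by the single set $K=\R^3$, and take $N(t)=\|\rho(t)\|_{L^{3/\g,\infty}}$. The set $\Sigma$ now has arbitrary finite measure. Step 2 applies to all $\tau$, Step 3 is not needed, and Step 4 gives \eqref{crit3}.
\end{proof}

\section{The critical criterion: Proof of Theorem \ref{Th1}}\label{Sec:proof1}

We first check that a bound on the weighted number of collisions rules out blow-up. For $p\in\{1,s\}$, the emissions of Proposition \ref{Prop:linear} satisfy
\begin{equation}\label{Sbound}
\|w^{-d}S_V(t)\|_{L^p_{x,z}}\le CL^{-\kappa}\|a_V(t)\|_{L^p}.
\end{equation}
Indeed, for $L\le1$, H\"older's inequality on the set in \eqref{emission} gives the factor $L^{-d/p'}\le L^{-\kappa}$. For $L\ge1$, use $L^{-2d/3}\le L^{-\kappa}$ and the fact that $w^{-d}$ belongs to every Lebesgue space on $Z$ of exponent greater than $1$.

\begin{lemma}\label{Lem:cont}
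Let $k\ge4d+2$ and $t_0<T_*<\infty$. Then
\[
\sum_L\sum_{V\in\cD_L}L^{-\kappa}\int_{t_0}^{T_*}\|a_V\|_{L^1}\,\md t=\infty .
\]
\end{lemma}

\begin{proof}
Suppose that the sum is finite. By \eqref{linear} and \eqref{Sbound}, $w^{-d}F(t)$ is bounded in $L^1_{x,z}$ on $[t_0,T_*)$. Hence $\Gamma(t,x)=\|w^{2d+2}f\|_{L^2_z}$, which is at most $C\|w^{3d+2}f\|_{L^8_z}$, is bounded in $L^\infty_tL^8_x$.

By \eqref{geom2}, $w(z)\le w(y)w(y_*)$ in every collision. So Lemma \ref{Lem:sup} of the Appendix, applied to $w^{d+2}f$, gives $w^{d+2}Q^+(f,f)\le C\Gamma^2$. Drop the loss term in \eqref{BE} and integrate along characteristics. For $t_0\le t<T_*$,
\begin{align*}
\int wf(t,x,z)\,\md z&\le C\|w^{d+2}f(t_0)\|_{L^\infty}+C\int_0^{t-t_0}\!\!\int_{\R^3}\frac{\Gamma(t-\tau,x-\tau v)^2}{(1+|v|)^4}\,\md v\,\md\tau\\
&\le C\|w^{d+2}f(t_0)\|_{L^\infty}+C\|\Gamma\|_{L^\infty_tL^8_x}^2\int_0^{T_*}\tau^{-3/4}\,\md\tau .
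\end{align*}
This contradicts Proposition \ref{Prop:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Suppose that $T_*<\infty$ and that $\cN_\ell\le\varepsilon_0\le1$ on some interval ending at $T_*$. By the scaling \eqref{scaling} with $\lambda_2=1$, we may assume $\ell=1$. The parameters will be chosen in the order $k$, $\varepsilon_0$, $W$, $\delta$. Let $\delta\le1$ be small, $t_0=T_*-\delta$ and $t_1\in(t_0,T_*)$. Define
\[
X=\sum_L\sum_{V\in\cD_L}L^{-\kappa}\int_{t_0}^{t_1}\|a_V\|_\cA\,\md t,\qquad
Y=\sum_L\sum_{V\in\cD_L}L^{-\kappa}\int_{t_0}^{t_1}\|a_V\|_{L^1}\,\md t .
\]

\emph{Step 1: Duhamel's formula.} On $[t_0,t_1]$ the solution is rapidly decaying. So $a_V$ is bounded by a multiple of $\min(L^\g,L^{-1})\langle x\rangle^{-4}\int_{v\in V}w^{-d-1}\md z$. Since $0<\kappa<\g$, both $X$ and $Y$ are finite.

For $j\ge0$, the function $F(t_0)\one_{2^j\le w<2^{j+1}}$ is an emission of scale $2^j$, with an intensity $a_j^0$ that decays rapidly in $2^j$ and in $x$. Thus $D=\sum_j\|a_j^0\|_\cA$ is finite, and it does not depend on $t_1$.

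By \eqref{linear}, $F$ is bounded by a superposition of functions $G$ as in Section \ref{Sec:generation}. They are generated by these emissions at time $t_0$, and by $C_1S_{V'}(t')\,\md t'$ for $t'\in[t_0,t_1]$ and cubes $V'$ of all scales $L'$. We insert this bound in \eqref{aV} and write $L^{-\kappa}=L'^{-\kappa}\xi^{-\kappa}$. Any estimate for a single emission that is summable over $\xi\in2^{\mathbb Z}$, uniformly in $L'$ and $t'$, then gives an estimate for $X$ or $Y$.

\emph{Step 2: Estimate of $X$.} Let $\nu_L(y)=\int_{L\le\theta<2L}f(y_*)\theta^\g\,\md y_*$. The inner integral in \eqref{aV} is at most $C_k\nu_L$. Apply \eqref{crit1} with $\mu=\nu_L$, $\varrho=\rho$ and $M'=M$. As $\sum_\xi\zeta(\xi)<\infty$,
\begin{equation}\label{X}
X\le C_k\,\varepsilon_0^{10/s'}(X+D)+C_k(1+M)(Y+D).
\end{equation}

\emph{Step 3: Estimate of $Y$.} Let $W\ge1$. If $w(y)<k\,w(y_*)$, then either $w(y_*)>W$, or $\theta\le2kW$ by \eqref{geom1}. The inner integral in \eqref{aV} is therefore at most
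\begin{equation}\label{split}
k^{-2}\mu_L^1+C_k\big(\mu_L^2+\mu_L^3\big).
\end{equation}
Here $\mu_L^1$ is the part of $\nu_L$ where $w(y)\ge k\,w(y_*)$, $\mu_L^2$ is the part where $w(y_*)>W$, and $\mu_L^3=\nu_L\one_{L\le2kW}$.

By \eqref{typeI}, $\mu_L^1$ vanishes for $w>6L$. Since $\sum_\xi\xi^{-\kappa}\min(1,\xi^2)<\infty$, Lemma \ref{Lem:once} bounds the contribution of the first term by $C_2k^{-2}(Y+D)$, with $C_2$ independent of $k$.

For $\mu_L^2$, conditions \eqref{mu} hold with $\varrho=\int_{w>W}f\,\md z$ and $M'=\min(M,\mathcal EW^{-2})$. For $\mu_L^3$, they hold with $\varrho=\rho$ and $M'=M$, and $L\delta\le2kW\delta$. For each $\xi$ we use the better of \eqref{crit1} and \eqref{crit2}. This gives
\begin{equation}\label{Y}
Y\le C_2k^{-2}(Y+D)+C_k\,\omega\,(X+D),
\end{equation}
where
\[
\omega=\sum_{\xi\in2^{\mathbb Z}}\min\Big\{(1+M)\zeta(\xi),\ \xi^{-\kappa}\Big[(\mathcal EW^{-2})^\beta\xi^\g+M^\beta(2kW\delta)^\g\Big]^{3/(2s')}\Big\}.
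\]
By dominated convergence, $\omega\to0$ as $W\to\infty$ and $W\delta\to0$.

\emph{Step 4: Conclusion.} Fix $k\ge4d+2$ with $C_2k^{-2}\le\frac12$. Then fix $\varepsilon_0$ so that $C_k\varepsilon_0^{10/s'}\le\frac12$ in \eqref{X}. These choices depend only on $\g$, $\alpha$ and $b$. We obtain
\[
X\le C_k(1+M)(Y+D),\qquad Y\le D+C_k\,\omega\,(X+D).
\]
Choose $W$ large and then $\delta$ small, so that the coefficient of $Y$ obtained by substituting the first inequality in the second is at most $\frac12$. Then $Y$ is bounded independently of $t_1$. This contradicts Lemma \ref{Lem:cont} and proves \eqref{main}.

Part 1 follows from \eqref{holder} and from $\int_{J'}(T_*-t)^{\g-1}\md t\le|J'|^\g/\g$. For Part 2, apply \eqref{main} with $\ell=1/n$ and $t_0\ge T_*-1/n$. The last assertions follow because the weak $L^3$ norm is bounded by the $L^3$ norm, and by H\"older's inequality.
\end{proof}

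\section{Scattering and concentration of mass: Proofs of Theorems \ref{Th2} and \ref{Th3}}\label{Sec:proof23}

We keep the value of $k$ fixed above.

\begin{proof}[Proof of Theorem \ref{Th2}]
Theorem \ref{Th1} gives $T_*=\infty$. For $t_1>t_0$, define $X$ and $D$ as before, with $\|\cdot\|_{s,1}$ in place of $\|\cdot\|_\cA$. Steps 1 and 2 of the previous proof, with \eqref{crit3} in place of \eqref{crit1}, give
\[
X\le C_k\,\varepsilon_0^{10/s'}(X+D).
\]
After decreasing $\varepsilon_0$ if necessary, $X\le D$ for all $t_1$.

Write $\phi^\sharp(t,x,z)=\phi(t,x+tv,z)$, and let $\mathsf S$ be the right-hand side of \eqref{linear}. By \eqref{Sbound} with $p=s$, the function
\[
\Phi=F^\sharp(t_0)+\int_{t_0}^\infty\mathsf S^\sharp\,\md t
\]
satisfies $w^{-d}\Phi\in L^s_{x,z}$. In particular it is finite almost everywhere. By \eqref{linear}, $F^\sharp(t)-\int_{t_0}^t\mathsf S^\sharp$ is nonincreasing in $t$, and it is bounded below by $-\Phi$. Hence $f^\sharp(t)$ converges almost everywhere to some $f_\infty$. It is dominated by $w^{-k}\Phi^{1/8}\in L^{8s}$, so it converges in $L^{8s}$. Interpolation with the conserved mass gives the result.
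\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3}]
Suppose that $T_*<\infty$ and $\int_0^1\mathsf m(\ell)\ell^{-3}\md\ell<\infty$. As $\mathsf m\le M$, the integral $H=\int_0^\infty\mathsf m(\ell)\ell^{-3}\md\ell$ is finite too. Define $t_0=T_*-\delta$, $Y$ and $D$ as in Section \ref{Sec:proof1}.

By Proposition \ref{Prop:linear}, every emission that occurs satisfies $S\le CL'^{-d}a$. For the initial emissions this is arranged by enlarging $a_j^0$. The particles emitted at one point are then spread, after a time $\tau$, over a ball of radius $8L'\tau$ with density at most $C(L'\tau)^{-3}$. Covering this ball by boundedly many balls of radius $L'\tau$, we get, in the setting of Section \ref{Sec:generation},
\[
\|h(t)\|_{L^1}\le CL\,\frac{\min\{\mathsf m(L'\tau),M'\}}{(L'\tau)^3}\,\|a\|_{L^1}.
\]
Integrate over $0<\tau<\delta$ and combine with Lemma \ref{Lem:once}:
\begin{equation}\label{massest}
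\int\|h\|_{L^1}\md t\le C\|a\|_{L^1}\min\Big\{1,\ \xi\int_0^{L\delta/\xi}\frac{\min\{\mathsf m(\ell),M'\}}{\ell^3}\,\md\ell\Big\}.
\end{equation}

Use the splitting \eqref{split}. The term $\mu_L^1$ is treated as before, since Lemma \ref{Lem:once} needs no hypothesis on $\rho$. For $\mu_L^2$ we have $M'\le\mathcal EW^{-2}$, and for $\mu_L^3$ we have $L\delta\le2kW\delta$. In both cases the minimum in \eqref{massest} tends to zero for each fixed $\xi$, uniformly in $L'$, as $W\to\infty$ and $W\delta\to0$. It is dominated by $\min(1,\xi H)$, and $\sum_\xi\xi^{-\kappa}\min(1,\xi H)<\infty$. For suitable $W$ and $\delta$ we therefore obtain $Y\le\frac34(Y+D)$, which contradicts Lemma \ref{Lem:cont}.

The last assertion follows because $\int_0^{1/2}\ell^{-1}|\log\ell|^{-1-\eta}\md\ell<\infty$ and $\rho$ is bounded on compact subintervals of $[0,T_*)$.
\end{proof}

\appendix

\section{Auxiliary results}

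\begin{lemma}\label{Lem:sup}
For $f\ge0$ on $Z$, we have $\|Q^+(f,f)\|_{L^\infty}\le C\|w^df\|_{L^2}^2$.
\end{lemma}

\begin{proof}
In the polyatomic case, use \eqref{kernel} and $\theta^{\g-d}\le1+\theta^{\g-d}\one_{\theta\le1}$. The last kernel is symmetric, and its integral in $y$ is bounded uniformly in $y_*$. Schur's test gives the bound $C(\|f\|_{L^1}^2+\|f\|_{L^2}^2)$.

In the monatomic case, write $y=v+\tau\omega$ and $y_*=v+\tau_*\omega_*$ in \eqref{kernel}, with unit vectors $\omega\perp\omega_*$. Since $\theta^{\g-1}\le C(\tau\tau_*)^{(\g-1)/2}$,
\[
Q^+(f,f)(v)\le C\int_{\bS}\int_{\omega\perp\omega_*}U(\omega)U(\omega_*)\le C\|U\|_{L^2(\bS)}^2,\qquad U(\omega)=\int_0^\infty f(v+\tau\omega)\,\tau^{\frac{1+\g}2}\,\md\tau .
\]
Finally, $\int_0^\infty\tau^{\g-1}w(v+\tau\omega)^{-2}\md\tau\le C$, so the Cauchy--Schwarz inequality gives $\|U\|_{L^2(\bS)}\le C\|wf\|_{L^2}$.
\end{proof}

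\begin{proof}[Proof of Proposition \ref{Prop:local}]
Write $\|f\|_k=\|w^kf\|_{L^\infty_{x,z}}$ and $\rho_1[h]=\int w|h|\,\md z$. In the definition of $\cG$ we have $\theta(z,y_*)\le Cw(y)w(y_*)$, and $\theta(z,y_*)\le Ck\,w(y_*)$ wherever $\chi=C_k$. Hence there is $k_0>d+1$ such that, for $k\ge k_0$ and $g,h\ge0$,
\begin{equation}\label{Linf}
C_0\,\cG[g;h]\le\big(\tfrac18\nu[h]+C_k\rho_1[h]\big)\|g\|_{L^\infty_z},\qquad
C_0\,\cG[g;h]\le C_k\,\rho_1[h]\,\|wg\|_{L^\infty_z}.
\end{equation}
We use the following consequence of Duhamel's formula. If $\nu\ge0$ and $|(\Tr+\nu)h|\le\frac14\nu A(t)+B(t)$ with $A$ nondecreasing, then
\begin{equation}\label{comparison}
\|h(t)\|_{L^\infty}\le\|h(0)\|_{L^\infty}+\tfrac14A(t)+\int_0^tB .
\end{equation}

\emph{Step 1: Bounds.} Set $f^0=0$ and solve $(\Tr+\nu[f^n])f^{n+1}=Q^+(f^n,f^n)$ with datum $f_0$. The iterates are nonnegative. By \eqref{dom}, \eqref{Linf} and \eqref{comparison}, the quantities $A_n(t)=\sup_{[0,t]}\|f^n\|_k$ satisfy
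\[
A_{n+1}(t)\le\|f_0\|_k+\tfrac14A_n(t)+C_k\int_0^t\|\rho_1[f^n]\|_{L^\infty}\,A_n .
\]
For $k=k_0$, this bounds the iterates on a short time interval. For larger $k$ the inequality is then linear, and Gronwall's lemma bounds them on the same interval. The function $\langle x\rangle^jw^kf^{n+1}$ obeys the same inequality, with an additional source at most $2j\langle x\rangle^{j-1}w^{k+1}f^{n+1}$. Induction on $j$ gives rapid decay, uniformly in $n$.

The same argument applies to a regular solution. If $\rho_1[f]$ is bounded on $[0,T)$ with $T<\infty$, then all weighted norms of $f$ are bounded on $[0,T)$.

\emph{Step 2: Differences.} With $h^n=f^n-f^{n-1}$,
\[
(\Tr+\nu[f^n])h^{n+1}=Q^+(h^n,f^n)+Q^+(f^n,h^n)-Q^+(h^n,h^n)-f^n\nu[h^n].
\]
Apply \eqref{dom}. Use the first bound in \eqref{Linf} for $\cG[w^k|h^n|;f^n]$, and the second for the other terms. Then $w^k$ times the right-hand side is bounded in absolute value by $(\frac14\nu[f^n]+B)\|h^n\|_k$, where $B$ depends on $k$ and on the bound for the iterates in $\|\cdot\|_{k+1}$. By \eqref{comparison}, the iterates converge in $\|\cdot\|_{k_0}$ on a short interval, whose length depends only on $\|f_0\|_{k_0+1}$. The limit is a regular solution. Together with Step 1, this gives existence and the continuation statement.

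The same estimate shows that the difference $h$ of two regular solutions satisfies $\|h(t)\|_k\le C'\|h(0)\|_k$ on compact time intervals, with $C'$ depending on their weighted norms. This proves uniqueness. Applied to $f$ and to the solutions $f(t,x+x_0+tv_0,v+v_0,I)$ with $(x_0,v_0)\to0$, it gives the bounds on $\nabla_{x,v}f$.
\end{proof}

\end{document}
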